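\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{{\cal H}}
\newcommand{\K}{{\cal K}}
\newcommand{\Ss}{{\cal S}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\newenvironment{enumroman}{\begin{enumerate}
\renewcommand{\theenumi}{$(\roman{enumi})$}
\renewcommand{\labelenumi}{$(\roman{enumi})$}}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf Multiplicity results for minimal two-spheres\\ in quarter-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every closed simply connected Riemannian $n$-manifold with sectional curvature $1/4 < K \le 1$ contains at least $(n-2)/3$ minimal two-spheres of area less than $16\pi$, and at least $3n/2-2$ embedded ones if $1/2 < K \le 1$. The metric is not assumed to be generic. The proofs rest on a Lusternik--Schnirelmann inequality for $O(3)$-equivariant minimax levels of the energy that does not need the Palais--Smale condition.
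\end{abstract}

\section{Introduction and statement of results}

Consider the energy
\[
E(u) = \frac12 \int_{S^2} |\nabla u|^2\, dx
\]
of maps from the unit sphere $S^2 \subset \R^3$ to a closed connected Riemannian $n$-manifold $M$, isometrically embedded in $\R^L$. We call a nonconstant smooth critical point of $E$ a \emph{harmonic sphere}. It is a conformal branched minimal immersion of area $E(u)$, and we call its image a \emph{minimal two-sphere}. Reparametrizations and branched covers therefore do not count as new minimal two-spheres. We study how many there must be when
\begin{equation} \label{pinch}
M \text{ is simply connected}, \qquad \delta \le K \le 1, \qquad \delta > 1/4,
\end{equation}
where $K$ is the sectional curvature. By the sphere theorem, $M$ is then a sphere.

The corresponding question for closed geodesics has a classical answer. Ballmann, Thorbergsson and Ziller \cite{BTZ} showed that every metric satisfying \eqref{pinch} has at least $g(n)$ simple closed geodesics with lengths in $[2\pi, 2\pi/\sqrt\delta]$, where
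\[
g(n) = n + 2^s - 1 \quad \text{for } 2^s \le n < 2^{s+1}.
\]
For minimal two-spheres, the following is known when $n = 3$:
\begin{enumroman}
\item Every bumpy metric and every metric of positive Ricci curvature on $S^3$ has four embedded minimal two-spheres (see Wang and Zhou \cite{WZ1}, and the earlier work of White \cite{Wh} and Haslhofer and Ketover \cite{HK}).
\item Every metric on $S^3$ has two (see Wang and Zhou \cite{WZ2}), and the recent preprints \cite{P1,P2} raise this number to four.
\end{enumroman}
These results depend on the codimension being one. For $n \ge 4$, the following is known:
\begin{enumroman}
\item Every metric on $S^n$ has one minimal two-sphere (see Sacks and Uhlenbeck \cite{SU} and Micallef and Moore \cite{MM}).
\item For metrics sufficiently close to the round one, several are obtained by perturbing the great two-spheres (see White \cite{Wh}).
\item For a \emph{generic} metric satisfying a pinching condition that holds when $1/2 < K \le 1$, the number of minimal two-spheres of Morse index $\lambda$, $n - 2 \le \lambda \le 2n - 5$, is at least the number of Schubert cells of dimension $\lambda - n + 2$ in the Grassmannian $G_3(\R^{n+1})$ (see Moore and Ream \cite{MR}).
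\end{enumroman}
This leaves open whether the theorem on closed geodesics has a two-dimensional counterpart, that is, whether \emph{every} quarter-pinched metric has a number of minimal two-spheres of small area that grows linearly with $n$. We show that it does. The argument of \cite{MR} needs genericity in order to apply Morse theory, and it needs the stronger pinching in order to exclude branched covers. We use Lusternik--Schnirelmann theory instead, and we allow covers to occur.

\begin{theorem} \label{T1}
Let $n \ge 4$ and assume \eqref{pinch}. Then $M$ contains at least $(n-2)/3$ distinct minimal two-spheres, and at least $(n-2)/2$ if $\delta > 1/3$. They are images of harmonic spheres $u$ of Morse index at most $2n - 5$ satisfying
\begin{equation} \label{window}
4\pi \le E(u) \le \frac{4\pi}{\delta}.
\end{equation}
\end{theorem}

Stronger pinching gives more spheres, and they are embedded.

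\begin{theorem} \label{T2}
Let $n \ge 4$ and assume \eqref{pinch} with $\delta > 1/2$. Then $M$ contains at least $g(n-1) \ge 3n/2 - 2$ distinct embedded minimal two-spheres with areas in $[4\pi, 4\pi/\delta]$.
\end{theorem}

We do not claim that these numbers are optimal. The bound $(n-2)/3$ exceeds one when $n \ge 6$, and the surfaces in Theorem \ref{T1} may be branched or may be doubly covered projective planes. For the generic metrics that it covers, \cite{MR} gives more spheres than Theorem \ref{T2} when $n$ is large.

Both theorems follow from an abstract result in which curvature does not appear. Fix $a > 0$ and an integer $\nu \ge 0$ such that
\begin{equation} \label{gap}
\text{every harmonic sphere in $M$ has energy $\ge a$ and Morse index $\ge \nu$.}
\end{equation}
For $\alpha \ge 1$, set
\[
e_\alpha(u) = \frac12 \big((1 + |\nabla u|^2)^\alpha - 1\big), \qquad E_\alpha(u) = \int_{S^2} e_\alpha(u)\, dx, \qquad \beta_\alpha(u) = \int_{S^2} x\, e_\alpha(u)\, dx \in \R^3.
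\]
Thus $E_1 = E$, and for $\alpha > 1$, $E_\alpha$ is the Sacks--Uhlenbeck energy on $X_\alpha = W^{1,2\alpha}(S^2,M)$. The group $G = O(3)$ acts on maps by $g \cdot u = u \circ g^{-1}$. Let $Y$ be the space of pairs $(P,u)$, where $P \in G_3(\R^{n+1})$ and $u$ is a continuous map from the unit sphere of $P$ to $M$. This is a bundle with structure group $G$ and fiber $C(S^2,M)$. Let $Y_\alpha$ be the associated bundle with fiber $X_\alpha$, and let $Y_0$ be the subbundle of constant maps. Invariant functionals on $X_\alpha$ are regarded as functions on $Y_\alpha$.

All homology and cohomology is singular, with coefficients in $\Z_2$. The ring $H^\ast(BG) = \Z_2[w_1,w_2,w_3]$ acts on $H^\ast(Y,Y_0)$ through the Stiefel--Whitney classes of the tautological bundle. For $\xi \in H^m(Y,Y_0)$, let $\Gamma_\alpha(\xi)$ be the set of relative $m$-cycles $\sigma$ of $(Y_\alpha,Y_0)$ with $\langle \xi, \sigma \rangle \ne 0$, let $|\sigma|$ denote the support of $\sigma$, and set
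\[
c_\alpha(\xi) = \inf_{\sigma \in \Gamma_\alpha(\xi)}\, \max_{|\sigma|}\, E_\alpha, \qquad c(\xi) = \lim_{\alpha \searrow 1} c_\alpha(\xi).
\]
The limit exists in $[0,\infty]$ because $c_\alpha(\xi)$ is nondecreasing in $\alpha$. Let $\K(\xi)$ be the set of harmonic spheres $u$ with $E(u) = c(\xi)$, Morse index at most $m$, and $|\beta_1(u)| \le a/2$, with the $C^1$ topology.

\begin{theorem} \label{T3}
Assume \eqref{gap}. Let $\xi \in H^m(Y,Y_0)$ with $c = c(\xi) < \infty$, and suppose that
\begin{equation} \label{adm}
c < 2a \quad \text{or} \quad m < 2\nu.
\end{equation}
\begin{enumroman}
\item \label{T3i} There is a harmonic sphere with energy $c$ and Morse index at most $m$.
\item \label{T3ii} Suppose that, for some $\eps > 0$, no harmonic sphere of Morse index at most $m$ has energy in $(c - \eps,c)$. Suppose also that $\K(\xi)$ is a finite disjoint union of closed invariant sets $\K_i$ that admit continuous equivariant maps $\K_i \to G/H_i$, where the $H_i$ are closed subgroups of $G$. If $w \in H^\ast(BG)$ is homogeneous of positive degree and restricts to zero on each $BH_i$, then
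\[
c(\xi \cup w) > c(\xi).
\]
\end{enumroman}
\end{theorem}

The usual proof of such an inequality applies to a fixed $\alpha > 1$. Here it does not suffice, since $c_\alpha(\xi)$ and $c_\alpha(\xi \cup w)$ could be different and have the same limit. We separate the limits by subtracting from $E_\alpha$ a small penalization that is inactive both near $\K(\xi)$ and on concentrated maps.

The equivariant setting and the use of the Morse index to exclude bubbling in degrees up to $2n - 5$ are those of \cite{MR}. To deduce Theorem \ref{T1}, we use that the symmetry exchanges two disjoint halves of the set of covers of a given surface, and that each surface accounts for boundedly many levels. Counts of this kind were made for the Br\'ezis--Nirenberg problem by Clapp and Weth \cite{CW} and, with the $\Z_2$-cohomological index, by Mercuri and Perera \cite{MP}, and for minimal hypersurfaces by Marques and Neves \cite{MN}.

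Section \ref{S2} reduces Theorem \ref{T3} to two compactness conditions, which are verified in Section \ref{S3}. In Section \ref{S4} we construct families of maps with energy at most about $4\pi/\delta$ and prove Theorems \ref{T1} and \ref{T2}.

\section{Abstract multiplicity results} \label{S2}

Throughout, $\alpha - 1$ is small. The Morse index of a critical point is the supremum of the dimensions of the subspaces on which the Hessian is negative definite.

Let $\Hh$ be the space of $\R^L$-valued spherical harmonics of degree at most $\ell$, and let $\Pi : L^2(S^2,\R^L) \to \Hh$ be the orthogonal projection. Let $\chi : \R^3 \times \Hh \to [0,1]$ be a smooth invariant function with $\chi(b,\cdot) = 0$ for $|b| \ge a/2$. For $s \ge 0$, set
\begin{equation} \label{J}
\Psi_\alpha(u) = \chi(\beta_\alpha(u), \Pi u), \qquad J_{\alpha,s} = E_\alpha - s \Psi_\alpha.
\end{equation}
Like $E_\alpha$ (see \cite[Section 2]{SU}), these are invariant $C^2$-functionals on $X_\alpha$. Theorem \ref{T4} below shows that, for each fixed $\ell$ and $\chi$, they have the following properties.
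\begin{enumerate}
\item[$(C_1)$] For $\alpha > 1$ and all sufficiently small $s \ge 0$, $J_{\alpha,s}$ satisfies the Palais--Smale condition.
\item[$(C_2)$] Let $\alpha_j \to 1$ and $s_j \to 0$, and let $u_j$ be a critical point of $J_{\alpha_j,s_j}$ of Morse index at most $m$. Suppose that $E_{\alpha_j}(u_j) \to c \in (0,\infty)$, that \eqref{adm} holds, and that either
\begin{enumerate}
\item[(a)] $\alpha_j > 1$ and $s_j = 0$ for all $j$, or
\item[(b)] $|\beta_{\alpha_j}(u_j)| \le a/2$ for all $j$.
\end{enumerate}
Then a subsequence converges in $C^1$ to a harmonic sphere with energy $c$ and Morse index at most $m$. In case (b) we also allow $u_j$ to be harmonic spheres, with $\alpha_j = 1$ and $s_j = 0$.
\end{enumerate}

Our first lemma is a Morse index estimate of the type given by Lazer and Solimini \cite{LS}. We prove it because $X_\alpha$ is not a Hilbert manifold and the critical points may be degenerate.

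\begin{lemma} \label{L1}
Let $J$ be an invariant $C^2$-functional on $X_\alpha$ satisfying the Palais--Smale condition, let $\xi \in H^m(Y,Y_0)$, and suppose that
\[
\sup_{Y_0} J < c := \inf_{\sigma \in \Gamma_\alpha(\xi)}\, \max_{|\sigma|}\, J < \infty.
\]
Then $J$ has a critical point at the level $c$ with Morse index at most $m$.
\end{lemma}

\begin{proof}
Let $Z \subset Y_\alpha$ be the compact set corresponding to the critical points at the level $c$, and suppose that all of them have index greater than $m$. Around a point of $Z$, a local trivialization and a chart of $X_\alpha$ identify an open subset of $Y_\alpha$ with $O \times B_{3r}$, where $O \subset G_3(\R^{n+1})$ is open and $B_{3r}$ is a ball in a Banach space. For small $r$, the ball $\overline{B}_{2r}$ is closed in $X_\alpha$, $J > \sup_{Y_0} J$ on $B_{3r}$, and there is an $(m+1)$-dimensional subspace $F$ with a Euclidean norm $|\cdot| \ge \|\cdot\|$ such that
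\[
d^2 J(z)(e,e) \le -2\kappa |e|^2 \quad \text{for } z \in B_{3r},\ e \in F
\]
with some $\kappa > 0$. Choose a continuous function $\zeta : Y_\alpha \to [0,r]$ that is positive at the given point and supported in $O' \times \overline{B}_r$, where $O' \subset O$ is compact. Finitely many sets $\{\zeta_i > 0\}$, $i = 1,\dots,N$, cover $Z$. We may use the same $\kappa$ for all of them and assume that each $r \le 1$.

Regard $\sigma \in \Gamma_\alpha(\xi)$ as a map defined on a finite $m$-dimensional complex, and let $\eps > 0$. On $\sigma^{-1}(\supp \zeta_i)$, the partial gradient $v = \nabla_F J \circ \sigma$ is a continuous map into $F \cong \R^{m+1}$. By general position, it is within $\eps$ of a nowhere vanishing continuous map $\tilde v$. Then $e = -\tilde v/|\tilde v|$ satisfies $\langle v, e \rangle \le \eps$, and hence
\begin{equation} \label{push}
J(\sigma + \zeta_i(\sigma)\, e) \le J(\sigma) + \eps - \kappa\, \zeta_i(\sigma)^2.
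\end{equation}
Replacing $\sigma$ by $\sigma + \zeta_i(\sigma)\, e$ is a homotopy that fixes the part in $Y_0$, so the new cycle is again in $\Gamma_\alpha(\xi)$.

Take $\sigma_j \in \Gamma_\alpha(\xi)$ with $\max_{|\sigma_j|} J \to c$, and apply this operation for $i = 1,\dots,N$ in turn, with $\eps = 1/j$. The resulting cycles $\sigma_j'$ still satisfy $\max_{|\sigma_j'|} J \to c$. We claim that they eventually avoid a fixed neighborhood of $Z$. Otherwise, along a subsequence, there are points $y_j^0 \in |\sigma_j|$ with successive images $y_j^1,\dots,y_j^N$ such that $y_j^N \to y \in Z$. Since $J(y_j^N) \to c$, \eqref{push} gives $\zeta_i(y_j^{i-1}) \to 0$ for each $i$. Now either $y_j^{i-1} = y_j^i$, or both points lie in the closed set $O' \times \overline{B}_{2r}$ of the $i$th chart, at distance at most $\zeta_i(y_j^{i-1})$ in the same fiber. By backward induction, $y_j^i \to y$ for all $i$. So $\zeta_i(y) = 0$ for all $i$, which is impossible.

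Since $G$ and $G_3(\R^{n+1})$ are compact, the neighborhood can be taken to come from an invariant neighborhood of the critical set in $X_\alpha$. The equivariant deformation lemma (see, e.g., \cite{Ba}), applied in each fiber, now pushes $\sigma_j'$ below the level $c$ for large $j$. This contradicts the definition of $c$.
\end{proof}

The second lemma is Hersch's normalization. For $b$ in the open unit ball of $\R^3$, let $\gamma_b$ be the conformal map of $S^2$ induced by the hyperbolic translation that takes $0$ to $b$. Then $\gamma_0$ is the identity and $\gamma_{gb} = g \gamma_b g^{-1}$ for $g \in G$.

\begin{lemma} \label{L2}
For $\sigma \in \Gamma_\alpha(\xi)$ and $\tau_0 > 0$, there is $\tilde\sigma \in \Gamma_\alpha(\xi)$ with $\max_{|\tilde\sigma|} E = \max_{|\sigma|} E$ and $\beta_1 = 0$ on $|\tilde\sigma| \cap \{E \ge \tau_0\}$.
\end{lemma}

\begin{proof}
For nonconstant $u \in X_\alpha$, the measure $e_1(u)\, dx$ has no atoms. So there is a unique $b(u)$ with $\int \gamma_{b(u)}(x)\, e_1(u)\, dx = 0$, and $b(u)$ is continuous and equivariant in $u$ (see \cite{DE,La}). By conformal invariance, $\beta_1(u \circ \gamma_{b(u)}^{-1}) = 0$. Take a continuous $\zeta : [0,\infty) \to [0,1]$ that vanishes near $0$ and equals $1$ on $[\tau_0,\infty)$. The equivariant homotopy $u \mapsto u \circ \gamma_{t \zeta(E(u))\, b(u)}^{-1}$, $t \in [0,1]$, preserves $E$ and fixes the constants, and we apply it to $\sigma$.
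\end{proof}

We will also use that $E_\alpha \to E$ and $\beta_\alpha \to \beta_1$ as $\alpha \searrow 1$, uniformly on compact subsets of $X_{\alpha'}$ for any $\alpha' > 1$. This follows from Dini's theorem. In particular,
\begin{equation} \label{upper}
c(\xi) \le \max_{|\sigma|}\, E \quad \text{for all } \sigma \in \Gamma_{\alpha'}(\xi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
\ref{T3i} For fixed $\alpha > 1$, maps with small $E_\alpha$ have small oscillation. They can be deformed equivariantly to constants by moving linearly to the mean value and projecting onto $M$. So $c_\alpha(\xi) > 0$, and Lemma \ref{L1} gives a nonconstant critical point of $E_\alpha$ at this level with index at most $m$. The energies of nonconstant critical points of $E_\alpha$ have a positive lower bound that is uniform for $\alpha$ near $1$ (see \cite[Theorem 3.3]{SU}). Hence $c > 0$, and $(C_2)$(a) gives the conclusion.

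\ref{T3ii} We first choose the penalization. The set $\K = \K(\xi)$ is compact by $(C_2)$(b), and we view it as a subset of $L^2(S^2,\R^L)$. Embed $G/H_i$ equivariantly in a finite-dimensional representation. Tietze extension, averaging over $G$, and a tubular retraction extend the map $\K_i \to G/H_i$ to an invariant open neighborhood $N_i$ of $\K_i$ in $L^2$. We take these neighborhoods disjoint and set $N = \bigcup N_i$. Choose $\ell$ so large that $\Pi \K \subset N$, and let
\[
U = \{(P,u) \in Y : \Pi u \in N\}.
\]
On the part of $U$ corresponding to $N_i$, the structure group of the tautological bundle reduces to $H_i$. So $w$ vanishes on the open set $U$.

Let $\chi_2 : \Hh \to [0,1]$ be smooth and invariant, equal to $0$ near $\Pi \K$, and equal to $1$ outside a compact invariant subset $C$ of $N \cap \Hh$. Let $\chi_1 : \R^3 \to [0,1]$ be smooth and radial, equal to $1$ for $|b| \le a/4$ and to $0$ for $|b| \ge a/2$. We use \eqref{J} with $\chi(b,h) = \chi_1(b)\, \chi_2(h)$, and set
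\[
c_{\alpha,s} = \inf_{\sigma \in \Gamma_\alpha(\xi)}\, \max_{|\sigma|}\, J_{\alpha,s}.
\]
Suppose that $c(\xi \cup w) \le c$. We claim that
\begin{equation} \label{drop}
\lim_{\alpha \searrow 1} c_{\alpha,s} = c - s \quad \text{for } 0 < s < c/2.
\end{equation}
Since $\Psi_\alpha \le 1$, we have $c_{\alpha,s} \ge c - s$. For the other inequality, let $\eta > 0$. By Lemma \ref{L2}, there are $\alpha' > 1$ and $\sigma \in \Gamma_{\alpha'}(\xi \cup w)$ such that $E < c + \eta$ on $|\sigma|$ and $\beta_1 = 0$ on $|\sigma| \cap \{E \ge c/2\}$. Represent $w$ by a cocycle that vanishes on all simplices in $U$, and subdivide $\sigma$ so that each simplex lies in $U$ or in $\{\Pi u \notin C\}$. The cap product $\sigma' = \sigma \cap w$ then belongs to $\Gamma_{\alpha'}(\xi)$, and $|\sigma'| \subset |\sigma| \cap \{\Pi u \notin C\}$. So for $\alpha$ close to $1$, we have $\Psi_\alpha = 1$ on $|\sigma'| \cap \{E \ge c/2\}$, and
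\[
\max_{|\sigma'|}\, J_{\alpha,s} \le \max \{c - s + 2\eta,\ c/2 + \eta\}.
\]
Since $\eta$ is arbitrary, \eqref{drop} follows.

Fix a small $s \in (0,\eps)$. Since $J_{\alpha,s} \le 0$ on $Y_0$, $(C_1)$ and Lemma \ref{L1} give a critical point $u_{\alpha,s}$ of $J_{\alpha,s}$ at the level $c_{\alpha,s}$ with index at most $m$. We have
\begin{equation} \label{insupp}
u_{\alpha,s} \in \supp \Psi_\alpha \quad \text{for all $\alpha$ sufficiently close to $1$.}
\end{equation}
Otherwise there would be $\alpha_j \searrow 1$ such that $u_{\alpha_j,s}$ is a critical point of $E_{\alpha_j}$ with index at most $m$ and $E_{\alpha_j}(u_{\alpha_j,s}) \to c - s$. Then $(C_2)$(a) would give a harmonic sphere with energy $c - s$ and index at most $m$, contrary to assumption.

By \eqref{drop} and \eqref{insupp}, we can choose $s_j \to 0$ and $\alpha_j \searrow 1$ so that $u_j = u_{\alpha_j,s_j}$ satisfies
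\[
E_{\alpha_j}(u_j) \to c, \qquad |\beta_{\alpha_j}(u_j)| \le a/2, \qquad \Pi u_j \in \supp \chi_2.
\]
By $(C_2)$(b), a subsequence converges in $C^1$ to some $u \in \K$. Then $\Pi u \in \supp \chi_2$, which contradicts the choice of $\chi_2$.
\end{proof}

\section{Compactness conditions} \label{S3}

This section establishes $(C_1)$ and $(C_2)$, and then the properties of harmonic spheres in pinched manifolds that are needed to apply Theorem \ref{T3}.

\begin{theorem} \label{T4}
Under \eqref{gap}, the functionals \eqref{J} satisfy $(C_1)$ and $(C_2)$.
\end{theorem}

\begin{proof}
For a vector field $V$ along $u$,
\begin{equation} \label{first}
dJ_{\alpha,s}(u)\, V = \alpha \int \Lambda_u\, (1 + |\nabla u|^2)^{\alpha-1} \langle \nabla u, \nabla V \rangle\, dx - \int \langle f_u, V \rangle\, dx,
\end{equation}
where $\Lambda_u(x) = 1 - s\, \nabla_b \chi \cdot x$ and $f_u = s\, \nabla_h \chi \in \Hh$, with the derivatives of $\chi$ taken at $(\beta_\alpha(u), \Pi u)$. The functions $\Lambda_u - 1$ and $f_u$ lie in fixed finite-dimensional spaces of smooth functions and are $O(s)$ uniformly in $u$ and $\alpha$. We take $s$ so small that $\Lambda_u \ge 1/2$.

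\emph{Proof of $(C_1)$.} A Palais--Smale sequence $(u_j)$ is bounded in $W^{1,2\alpha}$. So we may assume that $u_j \to u$ weakly and uniformly, and that $\Lambda_{u_j}$ converges uniformly. Testing \eqref{first} with the projection of $u_j - u$ onto $T_{u_j} M$ and using the weak convergence gives
\[
\int \Lambda_{u_j} \big\langle (1 + |\nabla u_j|^2)^{\alpha-1} \nabla u_j - (1 + |\nabla u|^2)^{\alpha-1} \nabla u,\ \nabla u_j - \nabla u \big\rangle\, dx \to 0.
\]
The integrand is at least a positive constant times $|\nabla u_j - \nabla u|^{2\alpha}$, so $u_j \to u$ in $X_\alpha$.

\emph{Proof of $(C_2)$.} By \eqref{first}, a critical point $u$ is also critical for $\int (\Lambda\, e_\alpha(u) - \langle f, u \rangle)\, dx$ with the smooth functions $\Lambda = \Lambda_u$ and $f = f_u$ held fixed. It is therefore smooth, by the regularity argument of \cite[Proposition 2.3]{SU}, and it satisfies
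\begin{equation} \label{EL}
|\Delta u - A(u)(\nabla u, \nabla u)| \le C (\alpha - 1)\, |\nabla^2 u| + Cs\, (1 + |\nabla u|),
\end{equation}
where $A$ is the second fundamental form of $M \subset \R^L$. Since $\alpha - 1$ is small, interior $L^4$ estimates give $W^{2,4}_{\rm loc}$ bounds for $u_j$ wherever $|\nabla u_j|$ is locally bounded. There a subsequence converges in $C^1_{\rm loc}$ to a harmonic map. The same is true after magnifying the domain.

\emph{Step 1: bubbles.} Suppose that $\sup_{B_{\rho/2}(x)} |\nabla u_j| \to \infty$. Let $y_j$ maximize $(\rho - d(y,x))\, |\nabla u_j(y)|$ over $\overline{B}_\rho(x)$, and set $\lambda_j = |\nabla u_j(y_j)|^{-1}$. Then $|\nabla u_j| \le 2/\lambda_j$ on a ball about $y_j$ that lies in $B_\rho(x)$ and whose radius divided by $\lambda_j$ tends to infinity. So, in isothermal coordinates, a subsequence of $u_j(y_j + \lambda_j\, \cdot)$ converges in $C^1_{\rm loc}$ to a nonconstant harmonic map of finite energy on $\R^2$. By removal of singularities \cite[Theorem 3.6]{SU}, it extends to a harmonic sphere, which we call a bubble.

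\emph{Step 2: two harmonic spheres cannot arise from disjoint regions.} Suppose that $\varphi_1$ and $\varphi_2$ are harmonic spheres, each a $C^1_{\rm loc}$ limit off a finite set of the $u_j$ magnified by $1/\lambda_{i,j}$, where either $\lambda_{i,j} \to 0$ or $\lambda_{i,j} = 1$. Suppose that compact subsets of the two punctured spheres correspond to disjoint parts of $S^2$ for large $j$. Then $c \ge E(\varphi_1) + E(\varphi_2) \ge 2a$. We show that also $m \ge 2\nu$, contradicting \eqref{adm}.

Set $W_j = (1 + |\nabla u_j|^2)^{\alpha_j - 1}$. Differentiating twice along $\exp_{u_j}(tV)$ gives
\begin{multline} \label{second}
d^2 J_{\alpha_j,s_j}(u_j)(V,V) = \alpha_j \int \Lambda_{u_j} W_j\, \Big(|\nabla V|^2 - \sum_{k=1}^2 \langle R(V,\partial_k u_j)\, \partial_k u_j, V \rangle\Big)\, dx\\
+ O(\alpha_j - 1 + s_j) \Big(\|V\|_\infty^2 + \int W_j\, |\nabla V|^2\, dx\Big).
\end{multline}
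Here the terms with second derivatives of $\chi$ are estimated by the Cauchy--Schwarz inequality and the bound on $E_{\alpha_j}(u_j)$. Let $F_i$ be a $\nu$-dimensional space of smooth vector fields along $\varphi_i$ on which $d^2 E(\varphi_i)$ is negative definite. Using logarithmic cutoffs, we may assume that these fields vanish near the punctures and near the finitely many zeros of $d\varphi_i$. Transplant $V_i \in F_i$ to a field $V_{i,j}$ along $u_j$ by rescaling and projecting onto $T_{u_j} M$. On its support,
\[
W_j = \mu_{i,j}\, (1 + o(1)), \qquad \mu_{i,j} = \lambda_{i,j}^{-2(\alpha_j - 1)} \ge 1.
\]
So for $V = \mu_{1,j}^{-1/2}\, V_{1,j} + \mu_{2,j}^{-1/2}\, V_{2,j}$, the right-hand side of \eqref{second} converges to
\[
d^2 E(\varphi_1)(V_1,V_1) + d^2 E(\varphi_2)(V_2,V_2),
\]
uniformly on bounded subsets of $F_1 \oplus F_2$. Hence $u_j$ has index at least $2\nu$ for large $j$.

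\emph{Step 3: the gradients are bounded.} Otherwise, along a subsequence, $|\nabla u_j| \to \infty$ at points converging to some $x_1$, and Step 1 gives a bubble. A second such point would give a second bubble, which Step 2 excludes. So we may assume that $u_j$ converges in $C^1_{\rm loc}(S^2 \setminus \{x_1\})$. The limit extends to a harmonic map on $S^2$, and it is constant by Step 2. Hence the measures $e_{\alpha_j}(u_j)\, dx$ converge to the mass $c \ge a$ at $x_1$, and $|\beta_{\alpha_j}(u_j)| \to c$. This is impossible in case (b).

In case (a) we use a known balancing identity (cf.\ \cite{LMM,MR,GZ}). Differentiating $E_\alpha$ at a critical point $u$ along the conformal vector field $\nabla (x \cdot x_1)$, whose divergence is $-2x \cdot x_1$, gives
\[
\int_{S^2} (x \cdot x_1)\, \psi_\alpha(|\nabla u|^2)\, dx = 0, \qquad \psi_\alpha(t) = \frac{\alpha t\, (1+t)^{\alpha-1} - (1+t)^\alpha + 1}{\alpha - 1}.
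\]
Since $\psi_\alpha(0) = 0$ and $\psi_\alpha'(t) = \alpha t\, (1+t)^{\alpha-2}$, we have $t - \log(1+t) \le \psi_\alpha(t) \le t^2$. So the nonnegative functions $\psi_{\alpha_j}(|\nabla u_j|^2)$ tend to zero locally uniformly away from $x_1$, while the bubble keeps their integrals near $x_1$ bounded away from zero. This contradicts the identity.

Thus a subsequence converges in $C^1(S^2)$ to a harmonic map $u$ with $E(u) = c$. By \eqref{second}, its index is at most $m$.
\end{proof}

From now on we assume \eqref{pinch}. Klingenberg's estimate then gives $\inj(M) \ge \pi$ (see, e.g., \cite{AM}). For a harmonic sphere $u$ and $p \in M$, let $\Theta(p)$ be the number of preimages of $p$, where a branch point of order $k$ is counted $k + 1$ times. The first part of the next lemma is a monotonicity argument of a familiar type (cf.\ \cite{CG}), and the second uses the method of \cite{MM} (cf.\ \cite{MR}).

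\begin{lemma} \label{L3}
Every harmonic sphere $u$ satisfies $E(u) \ge 4\pi\, \Theta(p)$ for all $p \in M$, and has Morse index at least $n - 2$. In particular, \eqref{gap} holds with $a = 4\pi$ and $\nu = n - 2$, and $u$ is an embedding if $E(u) < 8\pi$.
\end{lemma}

\begin{proof}
For the first claim, we may multiply the metric by a constant slightly larger than $1$ and assume that $\inj(M) > \pi$. Let $r = d(p,\cdot)$, and let $X = \cot(r/2)\, \nabla r$ for $0 < r \le \pi$ and $X = 0$ for $r > \pi$. This field is locally Lipschitz away from $p$. By Hessian comparison, its divergence along the surface satisfies
\[
\divg^\top X \ge \frac{2 \cos r - (1 + \cos r)\, |\nabla^\top r|^2}{1 - \cos r} \ge -1 \quad \text{for } 0 < r < \pi.
\]
Since $u$ is minimal, the integral of $\divg^\top X$ over $\{r > \eps\}$ equals $-\cot(\eps/2) \int_{\{r = \eps\}} |\nabla^\top r|$, which tends to $-4\pi\, \Theta(p)$ as $\eps \to 0$. So the area of $u$ is at least $4\pi\, \Theta(p)$.

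For the second claim, give ${\cal E} = u^\ast TM \otimes \mathbb C$ the holomorphic structure defined by $\nabla_{\bar z}$. By \cite{MM}, the Hermitian extension of $d^2 E(u)$ is
\[
I(V) = 4 \int \big(|\nabla_{\bar z} V|^2 - K_{\mathbb C}(V,u_z)\, |V \wedge u_z|^2\big),
\]
where $K_{\mathbb C}$ is the complex sectional curvature. Strict quarter-pinching implies $K_{\mathbb C} > 0$ (see \cite{He,BS}). The vector $u_z$ spans an isotropic holomorphic line subbundle ${\cal L}$ of degree at least $2$. The bundle ${\cal L}^\perp/{\cal L}$ has rank $n - 2$ and degree $0$, so it has $n - 2$ linearly independent holomorphic sections by the Riemann--Roch theorem. Since $H^1(S^2,{\cal L}) = 0$, they lift to holomorphic sections of ${\cal L}^\perp \subset {\cal E}$. No nontrivial combination of the lifts is a section of ${\cal L}$, so $I$ is negative definite on their span.
\end{proof}

We recall the factorization theorem for branched minimal immersions (see Gulliver, Osserman and Royden \cite{GOR} and Moore \cite{Mo}). For each minimal two-sphere $\Sigma$ there is a harmonic sphere $\varphi_\Sigma$ such that the harmonic spheres with image $\Sigma$ are exactly the maps $\varphi_\Sigma \circ R$, where $R : S^2 \to S^2$ is nonconstant and holomorphic or antiholomorphic. Their energies are $|\deg R|\, E(\varphi_\Sigma)$. Moreover, $\varphi_\Sigma$ can be chosen so that one of the following holds:
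\begin{enumroman}
\item $\varphi_\Sigma^{-1}(\varphi_\Sigma(x)) = \{x\}$ for almost all $x$, and we say that $\Sigma$ is of the \emph{first kind};
\item $\varphi_\Sigma$ is even and $\varphi_\Sigma^{-1}(\varphi_\Sigma(x)) = \{x,-x\}$ for almost all $x$, and we say that $\Sigma$ is of the \emph{second kind}.
\end{enumroman}
In the second case $\Sigma$ is a projective plane, and $E(\varphi_\Sigma) \ge 8\pi$ by Lemma \ref{L3}.

\begin{lemma} \label{L4}
Let $\K$ be an invariant set of harmonic spheres with image $\Sigma$.
\begin{enumroman}
\item \label{L4i} If $\Sigma$ is of the first kind, there is a continuous equivariant map $\K \to G/SO(3)$.
\item \label{L4ii} If $E = E(\varphi_\Sigma)$ on $\K$, there is a continuous equivariant map $\K \to G/H$, where $H = \{I\}$ if $\Sigma$ is of the first kind and $H = \{\pm I\}$ if it is of the second kind.
\end{enumroman}
\end{lemma}

\begin{proof}
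\ref{L4i} Choose a $2$-form $\varpi$ on $M$ with $\int \varphi_\Sigma^\ast \varpi = 1$, supported near the image of an injective immersed point. Then $\int (\varphi_\Sigma \circ R)^\ast \varpi = \deg R \ne 0$, and the sign of this integral is the required map.

\ref{L4ii} Each $u \in \K$ equals $\varphi_\Sigma \circ \gamma^{-1}$ for a conformal diffeomorphism $\gamma$ of $S^2$ that is unique up to right multiplication by $H$. Write $\gamma = g \gamma_b$ with $g \in G$. This decomposition is unique, and $g \gamma_b\, (-I) = (-g)\, \gamma_{-b}$. So $u \mapsto gH$ is well defined and equivariant. If $\varphi_\Sigma \circ \gamma_j^{-1}$ converges uniformly to a nonconstant map, then $(\gamma_j)$ is relatively compact, since otherwise a subsequence of $\gamma_j^{-1}$ would converge to a constant away from one point. Continuity follows.
\end{proof}

\section{Proofs of main theorems} \label{S4}

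To apply Theorem \ref{T3}, we need many classes $\xi$ with $c(\xi) \le 4\pi/\delta$. In the next two lemmas we multiply the metric by $\delta$, so that
\[
K \ge 1, \qquad \inj(M) > \pi/2, \qquad \operatorname{diam}(M) \le \pi.
\]
Fix $p \in M$ and identify $T_p M$ with $\R^n$. We sweep out the ball of radius $\pi/2$ about $p$ by geodesics, and its complement by the gradient flow of a concave function. That such flows contract distances goes back to Sharafutdinov \cite{Sh}. The function is obtained by the convolution smoothing of Greene and Wu \cite{GW}.

\begin{lemma} \label{L5}
For each $\eps > 0$ there is $h \in C^\infty(M)$ with $|h + \cos d(p,\cdot)| < \eps$ and $\nabla^2 h(v,v) \le -h\, |v|^2$ for all $v \in TM$. If $h_0 = \max h > 0$, then
\begin{equation} \label{grad}
h^2 + |\nabla h|^2 \ge h_0^2 \quad \text{on } M.
\end{equation}
\end{lemma}

\begin{proof}
The function $f = -\cos d(p,\cdot)$ is $1$-Lipschitz. By Hessian comparison, $(f \circ \gamma)'' + f \circ \gamma \le 0$ in the barrier sense along every unit speed geodesic $\gamma$. Let $f_\rho(x)$ be the average of $f(\exp_x v)$ over $v \in T_x M$ with respect to a radial mollifier supported in $|v| \le \rho$. This function is smooth for small $\rho$, and $|f_\rho - f| \le \rho$. If $v$ is a parallel field along $\gamma$ with $|v| \le \rho$, then the curve $\tilde\gamma = \exp_\gamma v$ has speed $1 + O(\rho)$ and acceleration $O(\rho)$. So $(f \circ \tilde\gamma)'' \le -f_\rho \circ \gamma + C\rho$ in the barrier sense, and hence in the sense of distributions. Averaging over $v$ shows that $h = f_\rho - C\rho$ has the required properties for small $\rho$.

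Join $x$ to a maximum point of $h$ by a geodesic of length $l \le \pi$. Since $h'' + h \le 0$ along it, $h_0 \le h(x) \cos l + |\nabla h(x)| \sin l$, and \eqref{grad} follows.
\end{proof}

\begin{lemma} \label{L6}
For each $\eta > 0$ there are $T > 1$ and a continuous map $\Phi : [-T,T] \times S^{n-1} \to M$, smooth on each of finitely many closed strips $[t_i,t_{i+1}] \times S^{n-1}$ covering its domain, such that
\begin{enumroman}
\item \label{L6i} $\Phi(-T,\cdot)$ and $\Phi(T,\cdot)$ are constant;
\item \label{L6ii} each point at distance $\pi/4$ from $p$ has exactly one preimage, near which $\Phi$ is a diffeomorphism, and every $\omega \in S^{n-1}$ is the second coordinate of such a preimage;
\item \label{L6iii} $\displaystyle \sup_\omega \int_{-T}^T |\partial_t \Phi(t,\omega)|^2\, dt \le 2 + \eta$ \ and \ $\displaystyle \int_{-T}^T \sup_\omega \|d_\omega \Phi(t,\omega)\|^2\, dt \le 2 + \eta$.
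\end{enumroman}
\end{lemma}

\begin{proof}
We first define $\Phi$ for all $t \in \R$. For $t \le 0$, let
\[
\Phi(t,\omega) = \exp_p(r(t)\, \omega), \qquad r(t) = 2 \arctan e^t.
\]
Then $r' = \sin r = \sech t$. So $|\partial_t \Phi| = \sech t$, and $\|d_\omega \Phi\| \le \sech t$ by the Rauch comparison theorem. The half-line $t \le 0$ contributes at most $1$ to each integral in \ref{L6iii}.

Take $h$ as in Lemma \ref{L5}. Since $\inj(M) > \pi/2$, $h_0$ has a positive lower bound as $\eps \to 0$. For $t \ge 0$, define $\Phi$ by
\[
\partial_t \Phi = \frac{\nabla h(\Phi)}{h_0}, \qquad \Phi(0,\omega) = \exp_p(\pi \omega/2).
\]
Set $H = h(\Phi)/h_0 \le 1$, and define $t_0$ by $\tanh t_0 = \eps/h_0$. Then $H(0,\omega) \ge -\tanh t_0$, and \eqref{grad} gives
\[
\partial_t H = |\partial_t \Phi|^2 \ge 1 - H^2.
\]
Hence
\[
\int_0^\infty |\partial_t \Phi|^2\, dt \le 1 + \tanh t_0, \qquad H(t,\omega) \ge \tanh(t - t_0).
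\]
Let $V = d_\omega \Phi(t,\omega)\, v$, where $v$ is a unit tangent vector to $S^{n-1}$. Then $|V(0)| \le 1$ and
\[
\frac12\, \partial_t |V|^2 = \frac{\nabla^2 h(V,V)}{h_0} \le -H\, |V|^2.
\]
So $\|d_\omega \Phi\| \le \cosh t_0\, \sech(t - t_0)$, and
\[
\int_0^\infty \sup_\omega \|d_\omega \Phi\|^2\, dt \le \cosh^2 t_0\, (1 + \tanh t_0).
\]
Both bounds tend to $1$ as $\eps \to 0$. We fix $\eps$ so that they are less than $1 + \eta/2$ and $h \ge -\eps$ implies $d(p,\cdot) > \pi/3$.

It remains to truncate. On $[-T,1-T]$, replace $r$ by the affine function that vanishes at $-T$ and agrees with $r$ at $1 - T$. The Lipschitz constant of $\Phi(T-1,\cdot)$ tends to $0$ as $T \to \infty$. On $[T-1,T]$, contract this map to one of its values along minimizing geodesics. The two new strips contribute $o(1)$ to the integrals as $T \to \infty$, so \ref{L6i} and \ref{L6iii} hold for large $T$. Since $h$ increases along the flow, $d(p,\Phi) > \pi/4$ for $t \ge 0$ when $T$ is large. This and $\inj(M) > \pi/2$ give \ref{L6ii}.
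\end{proof}

We return to the original metric and define a class $\tau \in H^{n-2}(Y,Y_0)$. Let $D$ be the space of triples $(P,u,x)$ with $(P,u) \in Y$, $x \in P$ and $|x| \le 1$. Let $D' \subset D$ be the subset where $|x| = 1$ or $u$ is constant. Evaluation defines a continuous map ${\rm ev} : D' \to M$. Since $Y_0$ is a neighborhood deformation retract in $Y$, there is a relative Thom isomorphism, and we let $\tau$ be the image of the generator of $H^n(M)$ under
\[
H^n(M) \xrightarrow{\ {\rm ev}^\ast\ } H^n(D') \longrightarrow H^{n+1}(D,D') \cong H^{n-2}(Y,Y_0).
\]

\begin{lemma} \label{L7}
If $w \in \Z_2[w_1,w_2]$ is homogeneous and nonzero in $H^\ast(G_2(\R^n))$, then
\[
c(\tau \cup w) \le \frac{4\pi}{\delta}.
\]
\end{lemma}

\begin{proof}
Write $\R^{n+1} = \R e_0 \oplus \R^n$, and let
\[
{\cal B} = \{(Q,y) : Q \in G_2(\R^n),\ y \in Q^\perp \subset \R^n,\ |y| \le 2\}.
\]
This is a disc bundle of rank $n - 2$ over $G_2(\R^n)$. Parametrize the unit sphere of $\R e_0 \oplus Q$, minus its poles, conformally by $(t,\theta) \mapsto (\tanh t)\, e_0 + (\sech t)\, \theta$, where $t \in \R$ and $\theta$ is a unit vector in $Q$. With $\Phi$ as in Lemma \ref{L6}, set
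\[
u_{Q,y}(t,\theta) = \begin{cases}
\Phi\big(t,\ \sqrt{1 - |y|^2}\; \theta + y\big) & \text{if } |y| \le 1\\[5pt]
\Phi\big((2 - |y|)\, t,\ y/|y|\big) & \text{if } 1 \le |y| \le 2
\end{cases}
\]
for $|t| \le T$, and extend it by constants to the two remaining caps. These maps are uniformly Lipschitz, depend continuously on $(Q,y)$ in $W^{1,2\alpha}$, and are constant when $|y| = 2$. So they define a map $\iota : ({\cal B}, \partial {\cal B}) \to (Y_\alpha,Y_0)$. By Lemma \ref{L6} \ref{L6iii} and conformal invariance,
\begin{equation} \label{energy}
E(u_{Q,y}) \le \frac{2\pi\, (2 + \eta)}{\delta}.
\end{equation}

The value of $\iota^\ast \tau$ on the fiber ${\cal B}_Q$ is the degree mod $2$ of the evaluation map on the $n$-sphere $\partial({\cal B}_Q \times \overline{B}^3)$. Choose $\omega \notin Q^\perp$, and let $q = \Phi(t,\omega)$ be the corresponding point from Lemma \ref{L6} \ref{L6ii}. The maps $u_{Q,y}$ with $|y| \ge 1$ omit $q$. The map $(y,\theta) \mapsto \sqrt{1 - |y|^2}\, \theta + y$ is a diffeomorphism from $\{|y| < 1\} \times (Q \cap S^{n-1})$ onto $S^{n-1} \setminus Q^\perp$. So $q$ has exactly one preimage, which is regular, and the degree is $1$. Hence $\iota^\ast \tau$ is the Thom class of ${\cal B}$.

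The tautological bundle pulls back to $\R e_0 \oplus Q$, so $\iota^\ast (\tau \cup w) \ne 0$ by the Thom isomorphism. Therefore $\iota({\cal B})$ supports a cycle in $\Gamma_\alpha(\tau \cup w)$. Since $\eta > 0$ is arbitrary, the conclusion follows from \eqref{upper} and \eqref{energy}.
\end{proof}

We need two facts about $H^\ast(G_2(\R^n))$ (see, e.g., \cite{St}). First, $w_1$ and $w_2$ satisfy no relations in degrees up to $n - 2$. Second,
\begin{equation} \label{cup}
w_1^{2^{s+1} - 2}\, w_2^{n - 2^s - 1} \ne 0 \quad \text{for } 2^s < n \le 2^{s+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $k = 2$ if $\delta > 1/3$, and $k = 3$ otherwise. Let $\Ss$ be the set of images of harmonic spheres that satisfy \eqref{window} and have index at most $2n - 5$. We may assume that $\Ss$ is finite, with $r_1$ elements of the first kind and $r_2$ of the second. Say that $\Sigma \in \Ss$ \emph{carries} the level $c \le 4\pi/\delta$ if $c$ is the energy of a harmonic sphere with image $\Sigma$. An element of the first kind carries at most $k$ levels, since $E(\varphi_\Sigma) \ge 4\pi$ and $1/\delta < k + 1$. An element of the second kind carries only the level $E(\varphi_\Sigma)$, since $2E(\varphi_\Sigma) \ge 16\pi > 4\pi/\delta$.

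Set $\tilde w = w_1^2 + w_2$. The class $w_1$ vanishes on $BSO(3)$. On $B\{\pm I\}$, the tautological bundle is a sum of three copies of a line bundle with first Stiefel--Whitney class $t$. There $w_1 = t$ and $w_2 = t^2$, so $\tilde w$ vanishes.

We define classes $\xi_j = \tau \cup w_1^{p_j}\, \tilde w^{q_j}$ inductively, starting from $p_0 = q_0 = 0$. Suppose that $p_j + 2q_j \le n - 3$. Then $c(\xi_j) \le 4\pi/\delta$ by Lemma \ref{L7}, and $\xi_j$ has degree at most $2n - 5 < 2(n-2)$. So Theorem \ref{T3} applies by Lemma \ref{L3}, and its part \ref{T3i} shows that some element of $\Ss$ carries $c(\xi_j)$. Let $p_{j+1} = p_j + 1$ if an element of the first kind does, and $p_{j+1} = p_j$ otherwise. Let $q_{j+1} = q_j + 1$ if an element of the second kind does, and $q_{j+1} = q_j$ otherwise.

Only finitely many levels are carried by $\Ss$, so the first hypothesis of Theorem \ref{T3} \ref{T3ii} holds. Sorting the maps in $\K(\xi_j)$ by their images splits this set into finitely many disjoint closed invariant subsets. By Lemma \ref{L4}, those of the first kind map equivariantly to $G/SO(3)$ and those of the second kind to $G/\{\pm I\}$. The class $w_1^{p_{j+1} - p_j}\, \tilde w^{q_{j+1} - q_j}$ vanishes on the classifying space of each subgroup that occurs. Hence
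\[
c(\xi_{j+1}) > c(\xi_j).
\]

Since $p_j + 2q_j$ increases at each step, there is a first $l$ with $p_l + 2q_l \ge n - 2$. The levels $c(\xi_0),\dots,c(\xi_{l-1})$ are distinct, so $p_l \le k r_1$ and $q_l \le r_2$. Therefore
\[
n - 2 \le k r_1 + 2 r_2 \le k\, (r_1 + r_2). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $4\pi/\delta < 8\pi$, Lemma \ref{L3} shows that every harmonic sphere satisfying \eqref{window} is an embedding. Its image $\Sigma$ is of the first kind, and its energy is $E(\varphi_\Sigma)$. We may assume that there are finitely many such images.

Let $2^s < n \le 2^{s+1}$ and $l = n + 2^s - 3$. By \eqref{cup}, there are $v_1,\dots,v_l \in \{w_1,w_2\}$ whose product is nonzero in $H^\ast(G_2(\R^n))$. Set $\xi_0 = \tau$ and $\xi_j = \xi_{j-1} \cup v_j$. By Lemma \ref{L7}, $c(\xi_j) \le 4\pi/\delta < 8\pi = 2a$ for $j = 0,\dots,l$. So Theorem \ref{T3} applies to each $\xi_j$, and by Lemma \ref{L4} \ref{L4ii} all the subgroups $H_i$ can be taken to be trivial. It follows that
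\[
c(\xi_0) < c(\xi_1) < \dots < c(\xi_l),
\]
and that each of these numbers is the area of an embedded minimal two-sphere. This gives $l + 1 = g(n-1)$ distinct spheres, and $g(n-1) \ge 3n/2 - 2$ because $2^s \ge n/2$.
\end{proof}

\end{document}
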